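\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newcommand{\out}{\mathrm{Out}(F_n)}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\Z}{\mathcal Z}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\ax}{\langle\phi\rangle}

\title{Morse Axes in $\mathrm{Out}(F_n)$ are Contracting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every Morse element of $\out$, reducible or not, has an axis that is contracting in every Cayley graph, and that its orbits in Outer Space are strongly contracting for the incoming balls of the Lipschitz metric. Each property characterizes the Morse elements. In a Cayley graph, a ball that just misses such an axis has a nearest point projection of logarithmic diameter. For the Whitehead generators and $n\ge4$ this bound is sharp.
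\end{abstract}
\maketitle

\section*{Introduction}

A pseudo-Anosov mapping class has an axis that is strongly contracting in Teichm\"uller space \cite{Mi} and contracting in the Cayley graph \cite{Be}. No other mapping class even has a Morse axis. Algom-Kfir \cite{AK} carried the first statement over to $\out$: the axis of a fully irreducible outer automorphism is strongly contracting for the Lipschitz metric $d_\X$ on Outer Space $\X$. She deduced that it is Morse in the Cayley graph. Bestvina--Feighn \cite{BF} and Dowdall--Taylor \cite{DT1} extended her theorem to geodesics that make definite progress in the free factor graph (see also \cite{HH2}). No other nondegenerate geodesic is strongly contracting \cite{DT2}.

These results leave two gaps. They do not reach reducible elements, some of which are Morse. They also say little about contraction in the word metric, which can be exponentially larger than $d_\X$. There the general theory of WPD elements gives only sublinear contraction, with no rate \cite{DY}. We address both gaps.

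A subset $A$ of a graph is \emph{contracting} (as in \cite{MM}) if there are a map $\pi$ from the graph to $A$ and a constant $C$ such that $\pi$ moves points of $A$ by at most $C$, and
\[ d(x,y)\le\max\{1,\,d(x,A)/C\}\quad\Longrightarrow\quad d(\pi x,\pi y)\le C. \]
This is a quasi-isometry invariant. It implies that $A$ is \emph{Morse}: quasi-geodesics with endpoints on $A$ stay near $A$.

Since $d_\X$ is not symmetric, Outer Space has two kinds of balls. The results above concern outgoing balls. For $A\subset\X$ let $p(x)$ be the set of $a\in A$ minimizing $d_\X(a,x)$. We say that $A$ is \emph{strongly contracting for incoming balls} if $p(x)\cup p(y)$ has uniformly bounded diameter whenever $d_\X(y,x)\le d_\X(A,x)$.

Let $\Z$ be the hyperbolic graph of one-edge splittings of $F_n$ over trivial or maximal cyclic subgroups \cite{Ho}. We prove

\begin{main}\label{A}
Let $n\ge3$ and let $\phi\in\out$ have infinite order. The following are equivalent.
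\begin{enumerate}
\item $\ax$ is Morse in $\out$.
\item $\phi$ is loxodromic on $\Z$.
\item $\ax$ is contracting in the Cayley graph of every finite generating set.
\item The orbits of $\ax$ in $\X$ are strongly contracting for incoming balls.
\end{enumerate}
\end{main}

Gupta and Wigglesworth \cite{GW} describe the elements in (2) by their laminations. They include all fully irreducible elements, for which (4) can also be extracted from \cite{DT1}, and many reducible ones.

The contraction does not depend on periodicity. Call $A\subset\out$ \emph{$\lambda$-progressive} if any two of its points are joined by a \emph{$\lambda$-path}: a sequence $(a_i)$ in $A$ with consecutive terms at word distance at most $\lambda$ and with $d_\Z(a_i,a_j)\ge|i-j|/\lambda-\lambda$. Here $d_\Z$ is measured on a fixed orbit. Every finitely generated subgroup that quasi-isometrically embeds in $\Z$ is progressive.

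\begin{main}\label{B}
Let $n\ge3$. A $\lambda$-progressive set $A$ is contracting in every Cayley graph of $\out$, and each orbit $Ax_0\subset\X$ is strongly contracting for incoming balls. The constants depend only on $n$, $\lambda$, the generating set and $x_0$.
\end{main}

One would like to have strong contraction in (3). This fails in the Cayley graph considered in \cite{AK}. Rafi and Verberne \cite{RV} found the same phenomenon in a mapping class group, for a specially chosen generating set.

\begin{main}\label{C}
Let $\phi$ be Morse. In any Cayley graph, the ball about $x$ of radius $r=d(x,\ax)\ge2$ has a nearest point projection to $\ax$ of diameter $O(\log r)$. For $n\ge4$ and the Whitehead generators, there are a Morse element $\phi$ and $c>0$ such that some balls of arbitrarily large radius $r$ miss $\ax$ and have projections of diameter at least $c\log r$. The same happens in the spine of $\X$.
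\end{main}

The main tool is an upper bound for word length. Let $t_1,\dots,t_n$ be a basis of $F_n$. For $g\in\mathrm{Aut}(F_n)$, we show that the length of $g$ in $\out$ is at most a constant times the largest length, in $\mathrm{Aut}(F_n)$, of the inner automorphisms defined by $g(t_1),\dots,g(t_n)$.

We do not prove that every non-periodic Morse quasi-geodesic is progressive. Nor do we decide whether some other generating set makes all Morse axes strongly contracting.

The sections are arranged as follows.
\begin{itemize}
\item Section 1 fixes notation and defines the cost of a segment.
\item Section 2 constructs Lipschitz maps that unfold any tree to a given rose.
\item Section 3 proves the bound on word length.
\item Section 4 proves Theorem \ref{B}, by a limiting argument based on Horbez's description of $\partial\Z$.
\item Section 5 proves Theorem \ref{A}.
\item Section 6 treats divergence and the WPD property, and proves Theorem \ref{C}.
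\end{itemize}

\emph{A note on notation}: in Sections 1--3, $C$ depends only on $n$, and $C(N)$ on $n$ and $N$. Their values may change from line to line.

\section{Preliminary notions}

Write $F=F_n$. In Sections 1--3 we allow $n\ge2$.

\subsection*{Trees, walls and the spine}
Unless we say otherwise, a \emph{tree} is a simplicial tree with a free cocompact action of $F$. We identify it with its quotient marked graph. The \emph{natural} vertices of a minimal tree are its branch points, and they cut it into natural edges.

The \emph{spine} $\K$ is the graph whose vertices are the minimal trees with their natural cell structure. Two are adjacent if one collapses onto the other. With its path metric $d$, it is quasi-isometric to $\out$. Any tree defines a vertex of $\K$ through its minimal subtree.

A \emph{morphism} is an equivariant map that, after subdivision, takes edges to edges. If every edge has at most $N$ preimages under a morphism $G\to G'$, then candidate loops have images of bounded length, so $d(G,G')\le C(N)$.

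An edge of a minimal tree divides $\partial F$ into two \emph{sides}. We call this partition a \emph{wall}, and use the same letter for the edge and its wall. The \emph{star} of a wall consists of the vertices of $\K$ that have this wall. For an integer $s\ge1$, let $d_s(x,y)$ be the least number of paths needed to join $x$ to $y$, each of length at most $s$ and contained in a star. Let $d_\infty$ be the graph metric in which two trees are adjacent if they share a wall. Then
\[ d_\infty\le d_s\le d\le s\,d_s,\qquad d_s\le N d_{Ns}, \]
and $(\K,d_\infty)$ is quasi-isometric to the free splitting graph. A segment in a minimal tree is \emph{confined} if it misses an orbit of edges.

\subsection*{Results that we use}
Let $\psi:\X\to\Z$ choose a one-edge collapse of each tree. The closure of $\X$ consists of the very small $\mathbb R$-trees.

\begin{enumerate}
\item[(F1)] \cite[Lemma 3.1]{BFH} Let $f$ be an equivariant map, linear on edges, from a minimal tree $G$ to a very small tree. Let $V$ be the total length of the images of the edges of $G/F$. Then $f[p,q]$ lies within $V$ of $[fp,fq]$. Hence $f$ sends the center of a tripod to within $V$ of the center of the corresponding tripod. For free targets this includes tripods of ends.
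\item[(F2)] \cite{HM1}, \cite[Theorem 2.1]{Ho} The space $(\K,d_\infty)$ is hyperbolic. If $G_0\to\dots\to G_m$ are morphisms of minimal trees whose composite has at least two gates at every point, then the $G_i$ lie uniformly close to a $d_\infty$-geodesic from $G_0$ to $G_m$.
\item[(F3)] \cite[Theorem 0.1 and its proof]{Ho} Suppose $x_j,y_j\in\X$ converge projectively to $X,X'$, and $\psi(x_j),\psi(y_j)$ converge to $\xi,\eta\in\partial\Z$. If some very small tree is compatible with both $X$ and $X'$, then $\xi=\eta$.
\item[(F4)] \cite[Lipschitz Projection Theorem]{HM3} $d_\Z(\psi y,\psi x)\le Cd_\X(y,x)+C$.
\item[(F5)] \cite{SW}, \cite[Theorem 1.1]{Pu} Let $X\to\Gamma$ be a surjective immersion of finite connected core graphs, with $\pi_1X$ a free factor of $\pi_1\Gamma$. Then it extends to a homotopy equivalence after attaching $\mathrm{rk}\,\Gamma-\mathrm{rk}\,X$ edges to $X$, each mapped to a point.
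\end{enumerate}

\subsection*{Sections and cost}
Three distinct points of $\partial F$ span a tripod in every $z\in\K$. A \emph{section} is the function assigning to $z$ the center of such a tripod, or a function built from these by taking medians. Sections commute with collapses, and every vertex of $z$ is the value of a section. The side of a wall on which a section lies does not depend on the tree.

Let $\K^\bullet$ be the graph of pairs $(z,p)$, where $z\in\K$ and $p$ is a vertex of $z$. An edge either moves $p$ across an edge of $z$, or collapses $z$ and carries $p$ along. This graph is a geometric model of $\mathrm{Aut}(F)$. The \emph{cost} $c_z[p,q]$ is the distance from $(z,p)$ to $(z,q)$. The cost of an arbitrary segment is that of the smallest natural edge path containing it.

For sections $a,b$, replacing $p$ by the median of $a,b,p$ is a $1$-Lipschitz self-map of $\K^\bullet$. So cost does not increase on passing to a subsegment, and it is subadditive under coverings. Also $|c_z[a,b]-c_{z'}[a,b]|\le2d(z,z')$.

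We use a version of the twisting number of \cite{CP}. Let $1\ne a\in F$, and project two points or ends $p,q$ of $z$ to points $\bar p,\bar q$ on the axis of $a$. Put $\tw_a(p,q)=k$ if $\bar q=a^k\bar p$, and $\tw_a(p,q)=k+\frac12$ if $\bar q$ lies strictly between $a^k\bar p$ and $a^{k+1}\bar p$. A collapse changes this number by at most $\frac12$, and moving $q$ across an edge changes it by at most $1$. Hence $|\tw_a(p,q)|\le c_z[p,q]$ for vertices $p,q$.

Let $R$ be the Cayley tree of a basis $t_1,\dots,t_n$. Its \emph{base section} $o$ is the center of $t_1^{+\infty},t_1^{-\infty},t_2^{+\infty}$. The ray from any point $p$ to $g^{+\infty}$ starts in the direction of $gp$. So $o$ is the only point $p$ from which $t_1p$, $t_1^{-1}p$ and $t_2p$ lie in three different directions. Put
\[ \|R\|_z=\max_i c_z[o,t_io]. \]

\begin{lemma}\label{cover}
For any $p\in z$, the segment $[p,o]$ is covered by four translates of the segments $[p,t_jp]$, and each $[o,t_io]$ by nine. Consequently, let an equivariant map $G\to z$ send each natural edge of a minimal tree $G$ to a segment, and let $R$ be obtained by collapsing a maximal subtree of $G/F$. Then each $[o,t_io]$ is covered by $C$ images of natural edges.
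\end{lemma}

\begin{proof}
The segment $[p,t_jp]$ contains the path from $p$ to the axis of $t_j$, and a fundamental domain of that axis. If the axes of $t_1,t_2$ are disjoint, then $o$ lies on the path from $p$ to one of them. Otherwise $o$ lies in their intersection $J$, and the path from $p$ to $J$ is the path to one of the axes. Since $t_1,t_2$ do not commute, $J$ is shorter than the sum of their translation lengths. So three fundamental domains of the longer one cover $J$. The other statements follow.
\end{proof}

\section{Unfolding a tree towards a rose}

The next construction is a form of Hatcher's surgery flow \cite{Ha}. Related retractions appear in \cite{HM0,HH1}.

Fix $R$. For $y\in\K$, let $R\to y$ be the morphism sending $[g,gt_i]$ to $[go,gt_io]$. If a tree maps to $y$, an edge \emph{over} $e$ is one that maps to a translate of the edge $e$.

\begin{lemma}\label{rho}
The morphism $R\to y$ factors as $R=\rho_1y\to\rho_uy\to\rho_vy\to\rho_0y=y$, for $1\ge u\ge v\ge0$, through minimal trees with the following properties.
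\begin{enumerate}
\item The family is right-continuous in $u$ and has finitely many jumps. At a jump every edge has at most $2n$ preimages.
\item If $y,y'$ share a wall $e$, then collapsing all edges not over $e$ turns $\rho_uy$ and $\rho_uy'$ into the same tree, compatibly with the maps from $R$. The map $\rho_u$ fixes $R$, and is $1$-Lipschitz for $d$ and for every $d_s$, $s\le\infty$.
\item The vertex $1\in R$ maps to $o\in\rho_uy$. Every natural edge of $\rho_uy$ lies in the image of an edge of $R$, and these images have cost at most $C\|R\|_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a bijection $\nu:F\to\mathbb N$. Give a side $h$ of a wall the weight $w(h)=\sum 3^{-\nu(g)}\in(0,1)$, summed over the $g$ with $go$ on the side $h$. The weight is increasing and injective. Let $h_g(e)$ be the side of $e$ away from $go$. Say that $e$ is \emph{cut} at the vertex $g\in R$ if $w(g^{-1}h_g(e))\le u$.

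Subdivide $R$ so that $R\to y$ is simplicial. Identify two preimages of an edge $e$ if $e$ is not cut at any original vertex of $R$ between them. This is an invariant equivalence relation. Let $\rho_uy$ be the quotient.

We show that these identifications are folds when performed in order of increasing distance, so that $\rho_uy$ is a tree. It suffices to treat equivalent preimages $\epsilon,\epsilon'$ of $e$ with no other preimage between them. The segment $J$ between them maps to a closed path on one side of $e$. Pair each edge of $J$ at which this path moves away from $e$, crossing $e'$ say, with the next edge at which it returns across $e'$. For a vertex $g$ between the paired edges we have $h_g(e')\supset h_g(e)$, so $e'$ is not cut at $g$. Thus each pair has already been identified. So $J$ has become a closed path, and identifying $\epsilon$ with $\epsilon'$ is a fold.

Nothing is cut at $u=0$, and everything is cut at $u=1$. Only finitely many orbits of pairs $(e,g)$ matter. Since $w$ is injective and $e$ has trivial stabilizer, at a given $u$ the wall $e$ becomes cut at no more than one new vertex. This gives (1). The relation on the preimages of $e$ depends only on the wall $e$. This gives the first part of (2), and shows that $\rho_u$ takes collapses to collapses and stars into stars.

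The three directions of $t_1,t_1^{-1},t_2$ at $1\in R$ stay distinct in $y$, hence in $\rho_uy$. So the vertex $1$ maps to the branch point $o$, every edge lies on a line that maps injectively to $y$, and $\rho_uy$ is minimal. The images of the edges of $R$ are natural edge paths, and they cover $\rho_uy$.

Finally take a shortest path $(z_j,p_j)$ in $\K^\bullet$ from $(y,o)$ to $(y,t_io)$. Taking medians, we may assume $p_j\in[o,t_io]$. The edge $[1,t_i]$ maps injectively to $z_j$, so $p_j$ lifts to a point on its image in $\rho_uz_j$. Consecutive lifts differ by a collapse or by a move across one edge. Rounding them to natural vertices gives a sequence in $\K^\bullet$ with bounded steps. This proves (3).
\end{proof}

By (1) and (F2), the family $\rho_uy$ is at bounded Hausdorff distance from a $d_\infty$-geodesic from $R$ to $y$. By (2), it stays within $d$-distance $d(R,y)$ of $R$.

\section{The cost of a basis bounds its distance}

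\begin{theorem}\label{Q}
For every Cayley tree $R$ and every $z\in\K$ we have $d(R,z)\le C\|R\|_z$.
\end{theorem}

By Lemma \ref{cover}, this gives the bound on word length stated in the introduction. We argue by induction on $n$, so throughout this section we assume the theorem in ranks $2,\dots,n-1$. In the lemmas $s=\infty$ is allowed, and the hypotheses on cost are then empty.

\subsection{Folding confined segments}

\begin{lemma}\label{sub}
Let $f:G\to z$ be an equivariant map from a tree to a minimal tree. Let $S\subset G/F$ be a connected subgraph of rank $r<n$ with at most $N$ edges, each sent to a point or to a segment of cost at most $s$. Put $H=\pi_1S$. Let $G'$ be obtained by \emph{folding $S$ completely}, that is, by replacing $S$ with $f(\tilde S)/H$. Then $d_s(G,G')\le C(N)$.
\end{lemma}

\begin{proof}
All the graphs below are obtained by substituting another graph for $S$, so they share a wall outside $S$. This settles the case $s=\infty$.

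Collapsing forests, we may assume $r\ge1$ and replace $\tilde S$ and $f(\tilde S)$ by the minimal $H$-subtrees $U$ and $z_H$. Let $v$ range over the vertices of a connected fundamental domain in $\tilde S$. The rest of $G$ is attached at the projections of the $v$ to $U$. The rest of $G'$ is attached at the projections of the $f(v)$ to $z_H$. Collapsing the $H$-tree, or sliding an attaching point across a natural edge, changes the marked graph by a bounded amount. So it suffices to pass from one configuration to the other in $C(N)s$ such moves.

If $r=1$, both $H$-trees are lines. The points $f(v)$ have pairwise twisting at most $C(N)s$, and we slide them around the circle.

Let $r\ge2$. The map $(z,p)\mapsto(z_H,\text{projection of }p)$ commutes with collapses, so it is coarsely Lipschitz between the pointed spines of $F$ and $H$. Thus the edges of $S$ have cost at most $Cs$ in $z_H$. Take a basis of $H$ by collapsing a maximal subtree of $U/H$, with base section $o$. By Lemma \ref{cover} and Theorem \ref{Q} in rank $r$, a path of length $C(N)s$ joins $U$ to $z_H$. By Lemma \ref{cover} again, each $f(v)$ projects to within cost $C(N)s$ of $o$. Slide the attaching points to $o$ in $U$, and carry them along the path. Then move them to their places one at a time along shortest paths in the pointed spine, carrying the others by sections.
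\end{proof}

\begin{lemma}\label{events}
Let $G\to y$ be a morphism to a minimal tree. Suppose $G$ is covered by the translates of $N$ segments, each mapped injectively to a confined segment of cost at most $s$. Then $d_s(G,y)\le C(N)$.
\end{lemma}

\begin{proof}
We fold $G$ to $y$. At each stage let $S_1,\dots,S_N$ be the images of the segments in the current graph. They are connected subgraphs. Their ranks do not decrease, and are less than $n$ because the segments are confined in $y$. The current graph has a cell structure with $C(N)$ edges, each a subsegment of one of the segments, in which the $S_i$ are subcomplexes.

Suppose $S_i$ is immersed in $y/F$ and further folding does not raise its rank. Its fundamental group is a free factor, so it does not change. As $S_i$ embeds in the corresponding cover of $y/F$, it maps injectively under that folding, and stays immersed.

Now proceed as follows. If some $S_i$ is not immersed, fold it completely. If all are immersed, perform Stallings folds until some rank increases or $y$ is reached. Between two complete foldings of $S_i$ its rank must increase, so there are at most $C(N)$ steps in all. Lemma \ref{sub} bounds the steps of the first kind. In a step of the second kind each $S_i$ maps injectively until the last fold, so each edge has at most $2N$ preimages.
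\end{proof}

A \emph{piece} is a pair $P=[a,b]$ of sections that lie on $[o,t_io]$ in every tree, for some $i$. Every vertex of $[o,t_io]$ in a given tree is the value of such a section. A \emph{division} of $R$ is a choice, for each $i$, of pieces $[a_0,a_1],\dots,[a_{k-1},a_k]$ with $a_0=o$ and $a_k=t_io$. In every tree these pieces cover $[o,t_io]$.

\begin{lemma}\label{pieces}
Let $\|R\|_y\le s$. Suppose $R$ has a division into at most $N$ pieces, and each piece $P$ is confined in some $y_P\in\K$ with $d_s(y_P,y)\le N$. Then $d_s(R,y)\le C(N)$.
\end{lemma}

\begin{proof}
For $x\in\K$, lift the segment $P\subset x$ to the image of the corresponding edge of $R$ in $\rho_ux$. Let $u(P,x)$ be the least $u$ for which the lift is confined, and let $m_Px$ be the corresponding tree. For a wall $e$ of $x$, let $u_e$ be the least $u$ for which the lift misses an orbit of edges over $e$, or $1$ if there is none. Then $u_e\ge u(P,x)$, and $u_e$ depends only on $P$ and $e$.

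We claim that $d_s(\rho_{u_e}x,m_Px)\le C(N)$ when $\|R\|_x\le(2N+1)s$. Assume $u_e>u(P,x)$, and let $G$ be the tree just before the parameter reaches $u_e$. In $G/F$ the lift of $P$ crosses every edge over $e$. The rest of $G/F$ consists of $C$ arcs, each inside a natural edge. These arcs contain no edge over $e$, so they are confined in $m_Px$, as is $P$. The claim follows from Lemmas \ref{rho} and \ref{events}.

Suppose $x,x'$ are joined by a path of length at most $s$ in the star of $e$ (for $s=\infty$, that they share $e$). Then $d_s(\rho_{u_e}x,\rho_{u_e}x')\le1$, and the claim gives $d_s(m_Px,m_Px')\le C(N)$. Apply this along a chain from $y$ to $y_P$, on which $\|R\|\le(2N+1)s$. Since $m_Py_P=y_P$, we get $d_s(m_Py,y)\le C(N)$.

Choose $P$ with $u(P,y)$ largest. Then all the pieces are confined in $m_Py$, and Lemma \ref{events} gives $d_s(R,m_Py)\le C(N)$.
\end{proof}

\subsection{Trees that are close in the free splitting graph}
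The following notion plays the part of the free splitting units of \cite{HM1}. Let $e$ be an edge of a minimal tree. A segment is \emph{$e$-reducible} if the $g$ for which it crosses $ge$ lie in one left coset of a proper, possibly trivial, free factor. This passes to translates and subsegments.

A confined segment is $e$-reducible for every $e$. Indeed it lies in a component of the preimage of a proper subgraph, and the stabilizer of that component is a proper free factor.

A morphism $G\to G'$ of minimal trees is \emph{$N$-reducible at} an edge $e$ of $G'$ if every natural edge of $G$ maps injectively to a union of $N$ segments that are $e$-reducible. It is \emph{$N$-reducible} if this holds for some $e$.

\begin{lemma}\label{units}
If $d_\infty(R,y)\le k$, there are $1=u_0\ge\dots\ge u_m=0$ with $m\le C(k)$ such that every $\rho_{u_i}y\to\rho_{u_{i+1}}y$ is $C(k)$-reducible.
\end{lemma}

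\begin{proof}
This is clear for $y=R$. Let $y,y'$ share a wall $e$, and let $\rho_uy\to\rho_vy$ be $N$-reducible at $c$. It suffices to cut $[v,u]$ into at most three intervals whose morphisms for $y'$ are $C(N)$-reducible.

We first cut it so that the morphisms for $y$ are $C(N)$-reducible at edges over $e$. Call a natural edge of $\rho_wy$ \emph{mixed} if it contains an edge over $c$ and an edge over $e$. If $\rho_wy$ has no mixed edge, its natural edges are confined in $\rho_vy$. Then $\rho_wy\to\rho_vy$ is $1$-reducible at every edge. This finishes the case in which no $w\in[v,u]$ has a mixed edge.

Otherwise take the least such $w$. The interval from $v$ to just before $w$ has been dealt with. The jump at $w$ is $2n$-reducible at every edge. In a mixed edge of $\rho_wy$, choose a preimage $c^*$ of $c$ and an edge $e^*$ over $e$. The morphism $\rho_uy\to\rho_wy$ is $N$-reducible at $c^*$. A segment that crosses $ge^*$ also crosses $gc^*$, with at most two exceptions at its ends. So this morphism is $3N$-reducible at $e^*$.

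Now we pass to $y'$, on any one of these intervals, with upper end $u$. Let $T$ be the common collapse of $\rho_uy$ and $\rho_uy'$ in Lemma \ref{rho}(2). A natural edge of $\rho_uy'$ maps to a path in $T$ whose interior vertices have valence two. Such vertices have trivial stabilizers, and the interior of the path embeds in $T/F$. So the path lifts to a segment of $\rho_uy$ contained in $C$ natural edges. The original natural edge and this lift cross the same edges over $e$, and so do their images. Hence reducibility at an edge over $e$ passes from $y$ to $y'$, with $N$ multiplied by $C$.
\end{proof}

\begin{lemma}\label{cheap}
If $G\to y$ is $N$-reducible and sends natural edges to segments of cost at most $s$, then $d_s(G,y)\le C(N)$.
\end{lemma}

\begin{proof}
Let the morphism be $N$-reducible at $e$. Take $R$ by collapsing a maximal subtree of $G/F$. By Lemma \ref{cover}, $\|R\|_y\le Cs$, and $R$ has a division into $C(N)$ pieces that are $e$-reducible in $y$. We now replace $e$ by the natural edge containing it. By Lemma \ref{pieces}, it suffices to find for each piece $P$ a tree $Y$, with $d_s(Y,y)\le C$, in which $P$ is a union of five confined edge paths.

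If $P$ crosses at most two translates of $e$, take $Y=y$. Otherwise, after translating, all those it crosses lie in $Be$ for a proper free factor $B$. Let $X$ be the image of $P$ in $y/B$. It is immersed in $y/F$, and $\pi_1X$ is a proper free factor. It has exactly one edge over $e$. That edge lies in the core of $X$, since an immersed path crosses it three times.

Apply (F5) to the core of $X$ and its image, and then add the edges of $y/F$ outside this image. We get a marked graph $Y\supset X$ and a homotopy equivalence $Y\to y/F$ under which $e$ has a single preimage. It has a cell structure with $C$ edges, each mapped to a point, an edge, or a subsegment of $P$. Folding completely the one or two components of $Y\smallsetminus e$ turns $Y$ into $y$. So $d_s(Y,y)\le C$ by Lemma \ref{sub}.

The tree $Y$ has the wall $e$, and in $Y$ the piece $P$ crosses the same translates of $e$ as in $y$. Consider the first and last natural edges of $P$ that carry these walls. Each is confined. The parts of $P$ before and after them miss $e$. The part between them lies over $X$, which has rank less than $n$, so it is confined too.
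\end{proof}

Lemmas \ref{rho}(3), \ref{units} and \ref{cheap} together give

\begin{prop}\label{close}
If $d_\infty(R,y)\le k$ and $\|R\|_y\le s$, then $d_s(R,y)\le C(k)$. In particular $d(R,y)\le C(k)s$.
\end{prop}

\subsection{Halving the cost}

\begin{proof}[Proof of Theorem \ref{Q}]
Let $s=\|R\|_z$. We will choose a large constant $K$, and then a large constant $k$, both depending only on $n$.

For each $i$ take a path of length at most $s$ in $\K^\bullet$ from $(z,o)$ to $(z,t_io)$, with marked points on $[o,t_io]$. Cut it into $K$ subpaths of length at most $s/K+1$. Extend each interior cut point to a section, the median of $o$, $t_io$ and a tripod center. This divides $R$ into $nK$ pieces $P$. If $z_P$ is the tree at the start of the corresponding subpath, then
\begin{equation}\label{short}
d(z,z_P)\le s,\qquad c_{z_P}(P)\le2(s/K+1).
\end{equation}

Suppose first that some Gromov product $(z|z_P)_R$, for $d_\infty$, is at most $k$. Unfold $z_P$ towards a rose obtained by collapsing $z$. This family contains a tree $y$ with $d_\infty(R,y)\le k+C$ and $d(z,y)\le s+2$. Then $\|R\|_y\le Cs$, and Proposition \ref{close} gives $d(R,z)\le C(k)s$.

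So assume all these Gromov products exceed $k$. Let $y$ be at distance $k$ from $R$ on a $d_\infty$-geodesic to $z$. By hyperbolicity, each family $\rho_uz_P$ contains a tree $y_P$ with $d_\infty(y_P,y)\le C$. If every $P$ were a union of nine confined edge paths in $y_P$, Lemma \ref{pieces} with $s=\infty$ would give $k\le C(K)$. Choose $k$ larger than this. Then some $P=[a,b]$, realized by its two sections in $y_P$, is not such a union.

A minimal edge path that crosses every orbit of edges is a union of two confined ones. So $P\subset y_P$ is a concatenation of five blocks, each crossing every orbit of natural edges. Let $f:y_P\to z_P$ be the morphism, and let $V$ be as in (F1). By Lemma \ref{rho}(3), $f$ maps $[o,t_io]$ injectively onto $[o,t_io]$. Each block has an image of length at least $V$. By (F1), applied to the tripod center and then to the median, $f(a(y_P))$ is within $2V$ of $a(z_P)$, and likewise for $b$. Hence the middle block maps into $[a(z_P),b(z_P)]$.

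By \eqref{short}, every natural edge of $y_P$ therefore has an image of cost at most $2(s/K+1)$. Lemma \ref{cover} gives a Cayley tree $R_1$ with $d(R_1,y_P)\le1$ and
\[ \|R_1\|_{z_P}\le C_0(s/K+1), \]
where the integer $C_0$ does not depend on $K$. Take $K=4C_0$. Then $\|R_1\|_{z_P}\le s/2$ once $s\ge4C_0$. On the other hand $\|R\|_{y_P}\le Cs$ by Lemma \ref{rho}(3), so $d(R,y_P)\le C(k)s$ by Proposition \ref{close}.

Let $D(s)$ be the supremum of $d(R,z)$ over all pairs with $\|R\|_z\le s$. We have shown that $D(s)\le Cs+D(s/2)$ for $s\ge4C_0$. Segments of bounded cost have bounded length, so $D(4C_0)$ is finite. Hence $D(s)\le Cs$.
\end{proof}

\section{Progressive sets are contracting}

From now on $n\ge3$. Fix $R$ and its base section $o$. We identify $g\in\out$ with $gR$ in $\K$ and with $gx_0$ in $\X$. Limits are taken along a fixed nonprincipal ultrafilter.

\subsection{A tree cannot follow both ends of an axis}
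A left-invariant pseudo-metric $\delta$ on $F$ \emph{follows} a tree $z$ \emph{with error} $\epsilon$ if the following holds. Whenever $[g_1o,g_2o]$ and $[g_3o,g_4o]$ share no edge of $z$, there are numbers $r_1,\dots,r_4$ such that
\[ \delta(g_i,g_k)\le r_i+r_k+\epsilon\ \text{ for all }i,k,\qquad
\delta(g_i,g_k)\ge r_i+r_k-\epsilon\ \text{ for }i\le2<k. \]
In $z$ itself, the median of $g_1o,g_2o,g_3o$ then lies on the four segments $[g_io,g_ko]$ with $i\le2<k$.

For $z\in\X$ let $\delta_z(g,h)$ be the distance from $go$ to $ho$, divided by $\max_i d_z(o,t_io)$. It follows $z$ with error $0$. By Lemma \ref{cover}, any limit of pseudo-metrics $\delta_{z_j}$ comes from an action without a global fixed point. Its minimal subtree is the projective limit of the $z_j$.

\begin{lemma}\label{follow}
Let $\psi(x_j)$ and $\psi(y_j)$ converge to $\xi,\eta\in\partial\Z$. Let $\delta_j$ follow both $x_j$ and $y_j$ with errors tending to $0$. Suppose $\lim\delta_j$ is the orbit pseudo-metric of an action on an $\mathbb R$-tree with a nontrivial very small minimal subtree $Y$. Then $\xi=\eta$.
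\end{lemma}

\begin{proof}
Let $X$ be the projective limit of the $x_j$. Any four elements of $F$ can be numbered so that $[g_1o,g_2o]$ and $[g_3o,g_4o]$ share no edge in almost every $x_j$. Then both $\lim\delta_j$ and $\lim\delta_{x_j}$ satisfy
\[ \delta(g_1,g_2)+\delta(g_3,g_4)\le\delta(g_1,g_3)+\delta(g_2,g_4)=\delta(g_1,g_4)+\delta(g_2,g_3), \]
and so does their sum. The sum is therefore the orbit pseudo-metric of an $\mathbb R$-tree, whose length function is the sum of those of $Y$ and $X$. Two minimal irreducible trees whose length functions add up to a length function are compatible \cite[Theorem A.10]{GL}. So $Y$ is compatible with $X$, and likewise with the limit of the $y_j$. Apply (F3).
\end{proof}

Let $A$ be $\lambda$-progressive. Then $\psi(A)$ is quasi-convex, and $d_\Z$ is comparable to the word metric on $A$. Let $\pi(x)\in A$ be a point whose image in $\Z$ is nearest to $\psi(x)$. By (F4), $\pi$ is coarsely Lipschitz on $\X$ and on $\K$. It moves points of $A$ a bounded amount.

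\begin{prop}\label{sep}
There is $L=L(n,\lambda,x_0)$ with the following property. Suppose $a$ lies on a $\lambda$-path in $A$ from $\pi(x)$ to $\pi(y)$, at least $L$ steps from both ends. Then
\begin{enumerate}
\item $d_\X(a,x)\le d_\X(y,x)+L$ if $x,y\in\X$;
\item $d(a,x)\le L\,d(x,y)$ if $x,y\in\K$.
\end{enumerate}
\end{prop}

\begin{proof}
Take counterexamples $x_j,y_j$ with $L=j$, translated so that $a=1$. After passing to a subsequence, the $\lambda$-paths converge pointwise to a bi-infinite one. Its image in $\Z$ has distinct ends $\xi,\eta$. By hyperbolicity, $\psi(x_j)\to\xi$ and $\psi(y_j)\to\eta$. In each case we contradict Lemma \ref{follow}.

(1) Take $\delta_j=\delta_{x_j}$. Its normalizing factor is at least a constant times $\exp d_\X(x_0,x_j)$. An optimal map $f:y_j\to x_j$ satisfies (F1) with $V\le\exp d_\X(y_j,x_j)$, which is negligible in comparison. The map $f$ sends $o$ to within $V$ of $o$. Given a quadruple in $y_j$ with median $w$ as above, let $r_i$ be the normalized distance from $f(w)$ to $g_io$. By (F1), these numbers show that $\delta_j$ follows $y_j$ with error tending to $0$.

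(2) Let $M_j=2d(x_j,y_j)$. For vertices $p,q$ of $x_j$, let $\Delta_j(p,q)$ be the least number of edge paths of cost at most $M_j$ into which $[p,q]$ can be cut. This is an invariant metric, monotone under inclusion of segments. Adjacent vertices are at distance $1$, and
\begin{equation}\label{add}
\Delta_j(p,w)+\Delta_j(w,q)\le\Delta_j(p,q)+1\qquad\text{for }w\in[p,q].
\end{equation}
Put $\mu_j=\max_i\Delta_j(o,t_io)$ and $\delta_j(g,h)=\Delta_j(go,ho)/\mu_j$. By Theorem \ref{Q},
\[ \mu_j\ge\|R\|_{x_j}/M_j\ge d(R,x_j)/(CM_j)\longrightarrow\infty. \]
By \eqref{add}, $\delta_j$ follows $x_j$ with error $1/\mu_j$.

It also follows $y_j$. Suppose $[g_1o,g_2o]$ and $[g_3o,g_4o]$ share no edge of $y_j$, and let $w$ be the section given by the median of $g_1o,g_2o,g_3o$. For $i\le2<k$, the median of $g_io,g_ko,w$ coincides with $w$ in $y_j$. So these two sections are within cost $M_j$ of each other in $x_j$. By \eqref{add}, the numbers $r_i=\Delta_j(g_io,w)/\mu_j$ work with error $3/\mu_j$.

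By \eqref{add}, the ultralimit of the spaces $(x_j,\Delta_j/\mu_j,o)$ is an $\mathbb R$-tree. By Lemma \ref{cover}, each of its points is moved at least $1/9$ by some $t_i$. It remains to show that its minimal subtree is very small, which we do as in \cite{Pa}.

The segment $[p,gp]\subset x_j$ contains the path from $p$ to the axis of $g$, and a fundamental domain of that axis. So if $g\ne1$ fixes a point in the limit, its fundamental domains have $\Delta_j$-length $o(\mu_j)$, and its fixed set is the limit of its axes. Thus $g$ fixes no tripod, and every root of $g$ has the same fixed set. If $g$ and $g'$ fix a common arc, their axes in $x_j$ overlap in a segment of $\Delta_j$-length comparable to $\mu_j$. This overlap is longer than the two fundamental domains together, so $g$ and $g'$ commute. Hence arc stabilizers are trivial or maximal cyclic, and tripod stabilizers are trivial.
\end{proof}

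\subsection{Contraction in the two metrics}

\begin{proof}[Proof of Theorem \ref{B}]
Let $x,y\in\K$ satisfy $d(x,y)<d(x,A)/L$. By Proposition \ref{sep}(2), a $\lambda$-path from $\pi(x)$ to $\pi(y)$ has fewer than $2L$ steps. So $A$ is contracting in $\K$, and hence in every Cayley graph.

Now let $x,y\in\X$. In this paragraph and the next, constants may depend on $\lambda$ and $x_0$. Apply Proposition \ref{sep}(1) with $a$ at $L$ steps from $\pi(x)$. We find $D$ such that $d_\X(y,x)\ge d_\X(\pi x,x)-C$ whenever $d_\Z(\pi x,\pi y)\ge D$.

If $d_\Z(\pi x,\pi y)\ge D$, a geodesic of $\X$ from $y$ to $x$ contains a point $y'$ with $D\le d_\Z(\pi x,\pi y')\le D+C$. As $\pi$ is coarsely Lipschitz,
\[ d_\X(y,x)=d_\X(y,y')+d_\X(y',x)\ge\tfrac1C\,d_\Z(\pi x,\pi y)+d_\X(\pi x,x)-C. \]
Taking $y\in A$ shows that $p(x)$ is nonempty and uniformly close to $\pi(x)$. If $d_\X(y,x)\le d_\X(A,x)$, the same inequality bounds $d_\Z(\pi x,\pi y)$. So $p(x)\cup p(y)$ has bounded diameter.
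\end{proof}

\section{Morse axes are contracting}

We now prove Theorem \ref{A}. By Theorem \ref{B}, (2) implies (3) and (4).

\subsection{Contracting axes are Morse}
The subgroup $\ax$ is undistorted \cite{Al}. Either (3) or (4) provides a projection from $\out$ to $\ax$ with two properties. It moves points at distance at most $r$ from $\ax$ by at most some $C(r)$. It also has image of diameter at most $D$ on balls of radius $f(r)$ about points at distance at least $r$, where $f(r)\to\infty$. For (4) this holds because $d_\X$ is at most a multiple of the word metric, and incoming balls contain finitely many orbit points.

So an excursion of length $\ell$ outside the $r$-neighborhood of $\ax$ has endpoints at distance at most $2C(r)+D+D\ell/f(r)$. For a quasi-geodesic and large $r$, this bounds $\ell$. Hence (1) holds.

\subsection{Morse elements are loxodromic}
We use the following consequence of \cite[Theorem 1.1]{HM2} and \cite[Theorem 1.1]{GW}.
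\begin{enumerate}
\item[(F6)] Suppose $\phi$ is not loxodromic on $\Z$. If $\phi$ has a filling attracting lamination, a power of $\phi$ fixes a vertex of $\Z$. If it has none, its $d_\infty$-orbits are bounded. If its attracting laminations do not fill even jointly, a power fixes a free splitting.
\end{enumerate}

Let $\phi$ be Morse, and let $E$ be the commensurator of $\ax$. For $h\in E$, the coset $h\ax$ is a quasi-geodesic at finite Hausdorff distance from $\ax$, hence uniformly close to it. So $\ax$ has finite index in $E$.

\begin{lemma}\label{recur}
For every $N$ there is $M$ such that each path of length at most $Nk$ from $1$ to $\phi^k$ comes within $M$ of at least $k/M$ elements of $\ax$.
\end{lemma}

\begin{proof}
A Morse quasi-geodesic is middle recurrent \cite[Theorem 1.4]{ADT}: a path of linearly bounded length between two of its points passes uniformly close to the middle third. So there are $M_0,M_1$ with the following property. An excursion outside the $M_0$-neighborhood of $\ax$, from near $\phi^i$ to near $\phi^j$, has $|i-j|\le M_1$ or has length at least $2N|i-j|$. Excursions of the second kind account for at most half of $[0,k]$. The other half is crossed in steps of bounded size.
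\end{proof}

Suppose $\phi$ is not loxodromic on $\Z$. We pass to powers of $\phi$ freely.

Suppose first that $\phi$ has a filling lamination and fixes a splitting with nontrivial edge group. The Dehn twist in that splitting has infinite order, grows linearly, and commutes with a power of $\phi$. Since $\phi$ grows exponentially, $E$ contains $\mathbb Z^2$, a contradiction.

Suppose next that $d_\infty(R,\phi^kR)$ is bounded. We have $\|R\|_{\phi^kR}=O(k)$. By Proposition \ref{close}, a path of length $O(k)$ joins $R$ to $\phi^kR$ inside boundedly many stars. By Lemma \ref{recur}, for large $k$ arbitrarily many of the trees $\phi^tR$ lie within a fixed distance of the star of a single one-edge splitting $S$. Only finitely many stars meet a given ball, so two of the splittings $\phi^{-t}S$ coincide.

By (F6) we are left with the case in which $\phi$ fixes a one-edge free splitting. Then a power of $\phi$ normalizes two commuting nonabelian free subgroups $N_1,N_2$ of $\out$. For an HNN extension $B*\langle t\rangle$, they consist of the maps $t\mapsto bt$ and $t\mapsto tb$, with $b\in B$. For $B_1*B_2$ with both ranks at least two, they are the inner automorphism groups of the two factors. If one factor is cyclic, $\phi$ also fixes an HNN splitting.

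Choose $u\in N_1\smallsetminus E$ and $v\in N_2\smallsetminus E$, and put $v_k=\phi^kv\phi^{-k}$. Since $uv_k=v_ku$, there is a path of length $O(k)$ through
\[ 1,\quad u,\quad u\phi^k,\quad uv_k\phi^k,\quad uv_k,\quad v_k,\quad v_k\phi^k,\quad\phi^k. \]
It stays near the three cosets $u\ax$, $uv_k\ax$ and $v_k\ax$. If more elements of $\ax$ lie within $M$ of a coset $h\ax$ than there are elements in an $M$-ball, then $h\in E$ by the pigeonhole principle. As $u,v_k\notin E$, Lemma \ref{recur} gives $uv_k\in E$ for all large $k$. Hence $u\phi^kv\in E$, and
\[ u\phi u^{-1}=(u\phi^{k+1}v)(u\phi^kv)^{-1}\in E. \]
So $u\in E$, a contradiction. This proves Theorem \ref{A}.\qed

\section{Applications}

\subsection{Divergence and the WPD property}

\begin{cor}
Every Morse element $\phi$ has at least quadratic divergence: a path from $\phi^{-r}$ to $\phi^r$ that avoids the $\epsilon r$-ball about $1$ has length at least a constant times $r^2$, for fixed $\epsilon>0$ and large $r$.
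\end{cor}

\begin{proof}
We have $d(x,\pi x)\le Cd(x,\ax)+C$. So the points of the path that project within $\epsilon r/2$ of $1$ are at distance at least $cr$ from $\ax$. By contraction, the projection needs a linear number of subpaths of linear length to cross this interval.
\end{proof}

\begin{cor}
Every element that is loxodromic on $\Z$, or on the cyclic splitting graph, is WPD for that action.
\end{cor}

For the cyclic splitting graph this was conjectured in \cite{GW}.

\begin{proof}
Horbez's theorem and (F4) hold for both graphs, so Proposition \ref{sep} does too. Fix $\epsilon$ and take $N$ large. If $g$ moves the images of $\phi^{-N}$ and $\phi^N$ by at most $\epsilon$, then $x=g\phi^{-N}$ and $y=g\phi^N$ project near $\phi^{-N}$ and $\phi^N$. Proposition \ref{sep}(2) bounds $d(1,x)$ in terms of $N$. So there are finitely many such $g$.
\end{proof}

\subsection{Shadows of balls in the Cayley graph}

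\begin{proof}[Proof of Theorem \ref{C}]
After $t$ steps, a geodesic starting at $x$ is at distance at least $r-t$ from $\ax$. So a geodesic of length at most $r$ can be cut into $O(\log r)$ parts, on each of which $\pi$ varies boundedly. Apply this from $x$ to a point $y$ of the ball, and from $y$ to its nearest points on $\ax$. This gives the upper bound.

\emph{The example.} Let $F=B*\langle c_0,c_1\rangle$, where $B$ has a basis $a,b,\dots$ of size $n-2\ge2$. Let $U(t)$ be a positive word in this basis and a letter $t$. We require it to contain $w^k$ for every positive word $w$ of length at most two, where $k$ is large. Put $c_{j+1}=c_{j-1}U(c_j)$. Let $\Phi$ be the automorphism that fixes $B$ pointwise and sends $c_j$ to $c_{j+1}$, and let $\phi=[\Phi^2]$. It is reducible.

\emph{The element $\phi$ is Morse.} The positive map on the rose has a single exponentially growing stratum, so $\phi$ has one attracting lamination. By (F6) and Theorem \ref{A}, it suffices to show that no power of $\Phi$ fixes a vertex $S$ of $\Z$. Suppose one does. Let $\mathcal B_j$ be the basis of $B$ together with $c_j,c_{j+1}$, and put
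\[ v_j=\min_{p\in S}\max_{t\in\mathcal B_j}d_S(p,tp). \]
This sequence is positive and periodic. Let $v$ be its maximum.

In the basis $\mathcal B_{j-1}$, the cyclically reduced word $c_{j+1}$ contains $w^k$ for each positive word $w$ of length at most two in the basis of $B$ and $c_j$. By (F1), translation lengths in $S$ satisfy $k\|w\|\le\|c_{j+1}\|+Cv\le C'v$. The characteristic sets of two elements $g,h$ are at distance at most $\|gh\|/2$. By Helly's theorem for trees, some point $p_j$ is therefore moved at most $Cv/k$ by $c_j$ and by the basis of $B$. Here $C$ depends only on $n$.

Choose $j$ with $v_j=v$. For large $k$, the segment $[p_j,p_{j+1}]$ has length at least $v/3$. Both $a$ and $b$ translate its middle along itself by at most $Cv/k$. So the non-commuting elements $[a,b]$ and $[a,b^2]$ fix an arc of $S$, which is impossible.

\emph{Nearest points.} Let $\theta_r$ fix $B$ and send $c_0\mapsto a^rc_0$ and $c_1\mapsto a^{-r}c_1$. The ends $\xi=\lim c_{2j}$ and $\eta=\lim c_{2j+1}$ are positive words starting with $c_0$ and $c_1$. They are fixed by $\Phi^2$, as is $a$. So $\tw_a(\xi,\eta)=0$ in the Cayley tree of every $\phi^t$. In the Cayley tree of $\theta_r$, the ends $\xi$ and $\eta$ leave the axis of $a$ at $a^{-r}$ and $a^r$, so $\tw_a(\xi,\eta)=2r$.

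Two roses that differ by a Whitehead automorphism are collapses of a common graph, so a generator changes the twisting by at most $1$. (We include the signed permutations among the generators. They do not change the rose.) Also $\theta_r$ is a product of $2r$ Nielsen moves. Hence $\theta_r$ is at distance exactly $2r$ from $\ax$, and $1$ is a nearest point. Likewise $\phi^K$ is a nearest point to $\phi^K\theta_r$.

\emph{A short path.} Consider a basis consisting of the basis of $B$ and
\[ \gamma=a^pw,\qquad\delta=a^{-p}c_{j+1}, \]
where $w$ is a prefix of the word $c_jU(c_{j+1})$ containing $c_j$. One move appends a letter of $B$ to $w$. To append $c_{j+1}$ when $p>0$ is even, apply $\gamma\mapsto a^{-1}\gamma a$ and $\delta\mapsto a\delta$, each $p/2$ times, and then $\gamma\mapsto\gamma\delta$. The result is
\[ \gamma=a^{p/2}wc_{j+1},\qquad\delta=a^{-p/2}c_{j+1}. \]
For $p<0$ replace $a$ by $a^{-1}$ in these moves. So $|p|+1$ moves append $c_{j+1}$ and halve $p$. When $w$ has become $c_{j+2}$, exchange the roles of $\gamma$ and $\delta$.

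Let $m$ be the number of letters $t$ in $U$. Put $r'=K|U|+1$ and $r=4^{Km}r'$. The procedure leads from $\theta_r$ to $\phi^K\theta_{r'}$ in
\[ 2(r-r')+2K|U|=2r-2 \]
moves. So the ball of radius $2r-1$ about $\theta_r$ misses $\ax$, and its nearest point projection contains both $1$ and $\phi^K$. Since $K\ge c\log r$, this is the lower bound.

In $\K$, a Whitehead move takes at most two edges, and an edge changes the twisting by at most $\frac12$. So the same argument applies there, with distances doubled.
\end{proof}

\end{document}
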